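# Homotopy Classes without Harmonic Maps or Harmonic Sections, in High Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the existence problem of Eells and Sampson has a negative answer in every sufficiently large dimension $m$. There are a real-analytic metric on the torus $T^m$, arbitrarily close to a flat one, a compact locally homogeneous nilmanifold $N$, and a homotopy class of maps $T^m\to N$ containing no smooth harmonic map, whatever its energy or index. The same therefore holds for harmonic sections of bundles with compact totally geodesic fibres. Totally geodesic spheres of every dimension are also constructed in simply connected nilpotent Lie groups.

*Keywords:* harmonic map, harmonic section, existence problem, nilmanifold, harmonic morphism, stress-energy tensor.

## 1. Introduction

This paper concerns the question of whether every homotopy class of sections of a bundle, with closed Riemannian base $M$ and closed Riemannian fibre $N$, has a harmonic representative. Benyounes, Loubeau and Wood [2] observe that their harmonic sections must be found by hand, because the standard existence theory does not apply. It is natural to ask whether any general theory is possible. For a product bundle harmonic sections are harmonic maps $M\to N$, and the question is that of Eells and Sampson [9]. Harmonic maps are smooth unless stated otherwise. We recall what is known.

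**(1) Non-positive curvature.** If $N$ has non-positive sectional curvature the answer is yes [9]. For sections see [24].

**(2) Surfaces.** If $\dim M=2$ the answer is yes when $\pi_2(N)=0$ [16, 19]. It is no for maps $T^2\to S^2$ of degree one [10], by an argument with holomorphic differentials which is special to surfaces.

**(3) Higher dimensions.** If $\dim M\ge3$, the infimum of the energy in a homotopy class need not be attained [23], and minimizing and min-max methods give maps which may be singular [21, 15]. This does not exclude other smooth critical points. Indeed, every class contains a harmonic map after a suitable conformal change of the metric of $M$ [8].

**(4) Domains with boundary.** On a Euclidean ball a Pohozaev identity bounds the energy of every harmonic map by its boundary values, and non-existence theorems follow [14]. On a closed manifold there is no such bound.

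To our knowledge, no class without a harmonic map was known for closed $M$ and $N$ with $\dim M\ge 3$.

**Theorem A.** *There exists $m_0$ with the following property. Let $m\ge m_0$. Every $C^\infty$-neighbourhood of the flat metric on $T^m=\mathbb R^m/2\pi\mathbb Z^m$ contains a real-analytic metric $g$ for which there exist:*

(a) *a compact $4$-step nilmanifold $N$, with a metric induced by a left-invariant one;*

(b) *a homotopy class of maps $(T^m,g)\to N$ containing no harmonic map.*

*Equivalently, the Riemannian product bundle $T^m\times N\to T^m$ has a homotopy class of sections containing no harmonic section.*

Thus the change of metric in [8] cannot be omitted. Since $N$ is aspherical, the existence theorem in (2) also fails in high dimensions. We have not estimated $m_0$, and the dimensions $3\le m<m_0$ are left open.

The construction starts from the following fact.

**Theorem B.** *For every $k\ge1$ there is a simply connected $4$-step nilpotent Lie group, with a lattice and a left-invariant metric, which contains a totally geodesic round $k$-sphere.*

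A closed geodesic in a simply connected nilpotent group was recently found by Wheeler [22]. For $k\ge2$, Theorem B answers a question of Cheeger, Haslhofer and Naber [5, §4], who asked whether nilmanifolds can contain harmonic spheres.

The main difficulty in Theorem A is to exclude harmonic maps of very large energy. In §3 we construct a nilpotent group $G$ whose dilations strictly increase lengths to first order, except along a left-invariant distribution. Locally, the only non-constant harmonic maps from $\mathbb R^m$ tangent to this distribution are radial projections onto spheres. In §4 we build a harmonic map from the torus with one singularity of this type. In §5 we show that no smooth harmonic map lies in its class.

Several tools are borrowed. High dimension is used as it is for the equator map of Jäger and Kaul [13], and the singularity is perturbed in the manner of [4]. The Hardy space method comes from Hélein [12] and Evans [11]. The use of a regularity scale, with summation of the monotonicity formula over scales, follows Cheeger and Naber [6].

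## 2. Harmonic Maps into Lie Groups

A subscript $i$ denotes evaluation on an orthonormal frame of $(M,g)$, and is summed when repeated. For $1$-forms with values in a Lie algebra put
$$[\omega\wedge\omega'](X,Y)=[\omega X,\omega'Y]-[\omega Y,\omega'X].$$

Let $G$ be a Lie group with left-invariant metric $h$. For $u\colon M\to G$, the form $\omega=u^{-1}du$ satisfies
$$d\omega+\tfrac12[\omega\wedge\omega]=0.\tag{2-1}$$
Given a $\mathfrak g^*$-valued $1$-form $A$, we call $u$ *$A$-harmonic* if it is critical for $\int\frac12|\omega|^2+A_i(\omega_i)$. Put $p=h(\omega,\cdot)+A$. Variations of $\omega$ have the form $d\psi+[\omega,\psi]$, so the Euler-Lagrange equations are
$$\operatorname{div}p(Z)=p_i([\omega_i,Z]),\qquad Z\in\mathfrak g.\tag{2-2}$$
Equivalently, the *current* $J=p\circ\operatorname{Ad}(u^{-1})$ is divergence-free.

We apply the stress-energy tensor of [1] to the difference of two solutions.

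**Lemma 2.1.** *Let $u,\bar u$ be harmonic, $\delta=\omega-\bar\omega$, and $\mathcal T=\frac12|\delta|^2g-h(\delta,\delta)$. Then*
$$(\operatorname{div}\mathcal T)(X)=h(\delta_i,[\delta_i,\bar\omega X])-h(\bar\omega_i,[\delta_i,\delta X]).$$

*Proof.* Subtracting the equations for $u$ and $\bar u$ gives
$$\begin{aligned}d\delta&=-\tfrac12[\delta\wedge\delta]-[\bar\omega\wedge\delta],\\ h(\operatorname{div}\delta,Z)&=h(\delta_i,[\delta_i+\bar\omega_i,Z])+h(\bar\omega_i,[\delta_i,Z]).\end{aligned}\tag{2-3}$$
Substitute these into $(\operatorname{div}\mathcal T)_k=-h(\delta_i,(d\delta)_{ik})-h(\operatorname{div}\delta,\delta_k)$. ∎

## 3. Example: Spheres in Nilpotent Groups

Let $m\ge2$ and write $\mathfrak{so}(m+1)=\mathfrak k\oplus\mathfrak p$, with $\mathfrak k=\mathfrak{so}(m)$, $\mathfrak p=\mathbb R^m$ and
$$[X,v]=Xv,\qquad [v,w]=wv^T-vw^T .$$
The Euclidean product on $\mathfrak p$, together with $\frac12\operatorname{tr}X^TY$ on $\mathfrak k$, is an invariant inner product $\langle\,,\rangle$.

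In $\mathbb R[\tau]/(\tau^5)$ put $e_1=\tau$, $e_2=\tau^2/2$, $e_3=-\tau^3/12$ and $e_4=\tau^4/24$, so that
$$e_1^2=2e_2,\qquad e_1e_2=-6e_3,\qquad e_1e_3=-2e_4,\qquad e_2^2=6e_4 .$$
For $\mathsf a=e_1-e_3$ we have
$$\mathsf s:=\sin\mathsf a=e_1+e_3,\qquad \mathsf c:=1-\cos\mathsf a=e_2+e_4.$$
Let $L$ be the simply connected group with Lie algebra
$$\mathfrak l=e_1\mathfrak p\oplus e_2\mathfrak k\oplus e_3\mathfrak p\oplus e_4\mathfrak k .$$
For $Z=\sum e_kZ^k$ define the positive definite form
$$h(Z,Z)=12|Z^1|^2-12\langle Z^1,Z^3\rangle+4|Z^3|^2+6|Z^2|^2-8\langle Z^2,Z^4\rangle+3|Z^4|^2 .$$
The derivation $D$ which multiplies $Z^k$ by its *weight* $k$ satisfies
$$h(Z,DZ)=12|Z^1-Z^3|^2+12|Z^2-Z^4|^2.\tag{3-1}$$
This vanishes exactly on $V=\mathsf s\,\mathfrak p\oplus\mathsf c\,\mathfrak k$.

Suppose $\omega=\mathsf s\alpha+\mathsf c\beta$ takes values in $V$. The four components of (2-1) are equivalent to
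$$d\alpha=0,\qquad d\beta=-[\alpha\wedge\alpha],\qquad[\beta\wedge\alpha]=0,\qquad[\beta\wedge\beta]=[\alpha\wedge\alpha].\tag{3-2}$$
With $A=0$ we have
$$p(Z)=6\langle\alpha,Z^1\rangle+2\langle\beta,Z^2\rangle-2\langle\alpha,Z^3\rangle-\langle\beta,Z^4\rangle.\tag{3-3}$$
The right side of (2-2) is $(4-12+2)\langle[\beta_i,\alpha_i],v\rangle$ for $Z=e_1v$, and $2\langle[\beta_i,\alpha_i],v\rangle$ for $Z=e_3v$. It vanishes in even weights. So (2-2) reduces to
$$\operatorname{div}\alpha=-[\beta_i,\alpha_i],\qquad\operatorname{div}\beta=0.\tag{3-4}$$

**Theorem 3.1.** *The map $S^{m-1}\to L$, $n\mapsto\exp(\mathsf an)$, is a homothetic totally geodesic embedding.*

*Proof.* Let $n$ be any map into $S^{m-1}$, and put $\alpha=dn$, $\beta=[dn,n]$. Since $[n,[n,dn]]=-dn$, for any function $f$ the form $\omega$ of $\exp(f\mathsf an)$ is
$$\mathsf an\,df+\sin(f\mathsf a)\,\alpha+(1-\cos f\mathsf a)\,\beta.\tag{3-5}$$
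For $f=1$ this is $\mathsf s\alpha+\mathsf c\beta$, whose squared length is $5|dn|^2$. As $[\beta_i,\alpha_i]=|dn|^2n$, equations (3-4) hold whenever $n$ is harmonic. In particular geodesics go to geodesics. ∎

The structure constants are rational, so $L$ has a lattice by Malcev's criterion. This proves Theorem B.

Every harmonic map into this sphere is harmonic in $L$. We now enlarge the group so that only horizontally conformal ones remain harmonic. Assume from now on that $m\ge5$.

Let $(v_k)$ be an orthonormal basis of $\mathfrak p$, and let
$$\mathfrak f=\{\varphi\in\operatorname{Hom}(\mathfrak p,\mathfrak k):\textstyle\sum_k\varphi(v_k)v_k=0\}.$$
This space acts on $\mathfrak l$ by the commuting derivations $e_1v\mapsto e_4\varphi(v)$, zero in the other weights. Give $\mathfrak f$ weight $3$. For a symmetric matrix $P$ put $\tilde P=(\operatorname{tr}P)I-mP$ and
$$\varphi_{P,v}(w)=(m-1)\big([Pv,w]+[Pw,v]\big)+[\tilde Pv,w].$$
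Then $\varphi_{P,v}\in\mathfrak f$, because $\sum[v,v_k]v_k=(1-m)v$ and $\sum[Pv_k,v]v_k=(\operatorname{tr}P)v-Pv$. Define $\partial_P$ on $\mathfrak f\ltimes\mathfrak l$ to be zero in weights $3$ and $4$, with
$$\partial_P(e_1v)=e_3(P+\tfrac12\tilde P)v+\varphi_{P,v},\qquad\partial_P(e_2X)=-e_4(PX+XP).$$
The $\partial_P$ raise weights by $2$. So they commute, and the derivation rule needs checking only on pairs of weight $1$. There
$$[\partial_P(e_1v),e_1w]=-2e_4[Pv,w]+(\text{a term symmetric in }v,w),$$
and the rule follows from $[Pv,w]+[v,Pw]=P[v,w]+[v,w]P$.

Let $G$ be the simply connected group with Lie algebra
$$\mathfrak g=\operatorname{Sym}(m)\ltimes(\mathfrak f\ltimes\mathfrak l),$$
where $\operatorname{Sym}(m)$ is abelian of weight $2$. This algebra is graded, rational and $4$-step nilpotent. Extend $h$ so that the three summands are orthogonal, with metrics on $\mathfrak f$ and then on $\operatorname{Sym}(m)$ so large that
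$$|[Z,Z']|\le C_0|Z||Z'|.\tag{3-6}$$
Throughout, $C_0$ denotes constants **independent of $m$**. The grading derivation $D$ still has $h(Z,DZ)\ge0$, with equality exactly on $V$.

For $V$-valued $\omega$, the harmonic map equations in $G$ are (3-4), together with the equations from $Z=\varphi$ and $Z=P$. By (3-3) these are
$$\langle\beta_i,\varphi(\alpha_i)\rangle=0\quad(\varphi\in\mathfrak f),\qquad\beta_i^T\beta_i+(m-2)\alpha_i\alpha_i^T=|\alpha|^2I.\tag{3-7}$$
If $\beta=[\alpha,n]$ for a unit vector $n\perp\alpha$, then $\beta_i^T\beta_i=|\alpha|^2nn^T+\alpha_i\alpha_i^T$. The second equation of (3-7) becomes
$$(m-1)\alpha_i\alpha_i^T=|\alpha|^2(I-nn^T),\tag{3-8}$$
and this implies the first, by the definition of $\mathfrak f$. Hence
$$u_*(x)=\exp(\mathsf a\,x/|x|)$$
is a harmonic map $\mathbb R^m\setminus\{0\}\to G$. To prove a converse we need some linear algebra.

**Lemma 3.2.** *Let $\alpha\colon\mathbb R^m\to\mathfrak p$ be linear, with image $W$ of dimension at least $3$.*

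(i) *If $\gamma$ is $\mathfrak p$-valued and $[\alpha\wedge\gamma]=0$, then $\gamma=0$.*

(ii) *Let $\beta$ be $\mathfrak k$-valued, with $[\beta\wedge\alpha]=0$. If $W=\mathfrak p$ then $\beta=0$. If $W=n^\perp$ with $|n|=1$, then $\beta=[P\alpha,n]$ for a symmetric endomorphism $P$ of $W$.*

(iii) *If $|n|=1$ and $v,w\perp n$, then $[[v,n],[w,n]]=[v,w]$.*

*Proof.* (i) Let $\alpha X_1,\alpha X_2,\alpha X_3$ be independent. The equations $\alpha X_k\wedge\gamma X_l=\alpha X_l\wedge\gamma X_k$ force $\gamma X_k=c_k\alpha X_k$, with $c_k+c_l=0$ for $k\ne l$. So each $c_k$ vanishes.

(ii) The tensor $\langle\beta(X)\alpha Y,\alpha Z\rangle$ is symmetric in $X,Y$ and skew in $Y,Z$, hence zero. If $W=n^\perp$ this gives $\beta=[\gamma,n]$ with $\gamma\perp n$, and the hypothesis says that $\langle\gamma X,\alpha Y\rangle$ is symmetric.

(iii) Multiply the matrices. ∎

**Proposition 3.3.** *Let $\omega$ be a $V$-valued solution of (2-1) and (2-2), with $A=0$, on a connected open subset of $\mathbb R^m$. Then either $\omega=0$, or for some $x_0\in\mathbb R^m$*
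$$|\omega|^2=5(m-1)/|x-x_0|^2 .$$

*Proof.* Solutions are real-analytic, so we may work locally. By (3-7), $\alpha=0$ implies $\omega=0$. Suppose $\alpha\ne0$, with image $W$.

By (3-7) the eigenvalues of $\alpha_i\alpha_i^T$ are at most $|\alpha|^2/(m-2)$, so $\dim W\ge m-2$. If equality holds then $\beta$ kills $W$. If $\dim W=m$ then $\beta=0$, by Lemma 3.2. Both contradict the last equation of (3-2). Hence $W=n^\perp$ and $\beta=[P\alpha,n]$.

The same equation now gives $Pv\wedge Pw=v\wedge w$, so $P=\pm I$. Choose the sign of $n$ so that $\beta=[\alpha,n]$. Then $d\beta=-[\alpha\wedge dn]$, so $\alpha=dn$ by (3-2) and Lemma 3.2(i). By (3-4) and (3-8), $n$ is a harmonic, horizontally conformal submersion to $S^{m-1}$. It is therefore a harmonic morphism with one-dimensional fibres.

By Bryant's classification [3, Theorem 3], such a harmonic morphism on an open subset of $\mathbb R^m$, $m\ge4$, is locally of one of two types:

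- the quotient by a Killing field $Y$, the target metric being a constant multiple of $|Y|^{2/(m-3)}$ times the quotient metric;
- the normal projection onto a hyperplane or hypersphere, the target metric being a constant multiple of the induced one.

In the first case the scalar curvature of the target extends to an analytic function on the connected set $\{Y\neq0\}\subset\mathbb R^m$. It vanishes if $Y$ is a translation. Otherwise, by scaling, it tends to zero along any ray from the origin on which the linear part of $Y$ is non-zero. So it is not a positive constant. Hence $n$ is a radial projection, and $|dn|^2=(m-1)/|x-x_0|^2$. ∎

## 4. A Singular Harmonic Map

Let $M=\mathbb R^m/2\pi\mathbb Z^m$ and $M^*=M\setminus\{0\}$, and let $B_s$ be the coordinate ball of radius $s$ about $0$. We describe a metric $g$ by $\sigma=\sqrt{\det g}\,g^{-1}$, which determines it since $m>2$. Let $\mathfrak n\subset\mathfrak g^*$ be the annihilator of $\mathsf c\,\mathfrak k$.

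We first cut off $u_*$ at the cost of a forcing term $A$. We then enlarge the target so that the map generates this term itself.

Fix a smooth function $\chi$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $0<\rho\le1$ put $f=\chi(|x|/\rho)$, $n=x/|x|$ and
$$u_0=\exp(f\mathsf an)\colon M^*\to G .$$

**Lemma 4.1.** *For the flat metric, $u_0$ is $A_0$-harmonic for a smooth $\mathfrak n$-valued form $A_0$ supported in $\{\rho\le|x|\le2\rho\}$. If $X_0=\sum x^k\partial_k$, then*
$$|\omega_0(X_0)|\le C_0,\qquad|x|\,(|\omega_0|+|A_0|)\le C_0\sqrt m .$$

*Proof.* The current $J_*$ of $u_*$ and the form $\beta=[dn,n]$ are divergence-free and have no radial part. So
$$J_0(Z)=fJ_*(Z)+(f^4-6f^3+5f)\langle\beta,Z^2\rangle$$
is divergence-free. Put $p_0=J_0\circ\operatorname{Ad}(u_0)$ and $A_0=p_0-h(\omega_0,\cdot)$. Then $A_0$ vanishes where $f=1$, and outside $B_{2\rho}$. For $X\in\mathfrak k$, (3-3) gives
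$$p_*\big(\operatorname{Ad}(\exp t\mathsf an)\,\mathsf cX\big)=(1+12t+6t^2)\langle\beta,X\rangle .$$
Taking $t=f-1$ yields $p_0(\mathsf cX)=f^4\langle\beta,X\rangle$, which equals $h(\omega_0,\mathsf cX)$ by (3-5). So $A_0$ is $\mathfrak n$-valued. The bounds follow from (3-5), (3-6) and $|dn|=\sqrt{m-1}/|x|$. ∎

Let $C^k_\gamma$ be the Banach space of locally $C^{k,1/2}$ functions $\xi$ on $M^*$ for which the functions $s^{-\gamma}\xi(sx)$, $0<s\le1$, are bounded in $C^{k,1/2}(B_2\setminus B_1)$. For $0<\gamma<1$ take $\xi\in C^2_\gamma$, $A\in C^1_{\gamma-1}$ and $\sigma\in I+C^1_\gamma$. Put $u=\exp(\xi)u_0$ and
$$\Phi(\xi,A,\sigma)=\textstyle\sum\partial_k(\sigma^{kl}J_l),$$
where $J$ is the current of $(u,A)$. Near $0$ the map $u_0$ is harmonic and homogeneous. So $\Phi$ is a smooth map into the space of functions in $C^0_{\gamma-2}$ with integral zero. It vanishes at $(0,A_0,I)$.

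**Lemma 4.2.** *There are $\gamma\in(0,1)$ and smooth $\mathfrak n$-valued forms $A_1,\dots,A_d$ such that $(\xi,\lambda)\mapsto\Phi(\xi,A_0+\sum\lambda_kA_k,I)$ has surjective Fredholm differential at $0$.*

*Proof.* The derivative $\mathcal L$ in $\xi$ is the Jacobi operator. It is elliptic and formally self-adjoint, and $|x|^2\mathcal L$ is dilation-invariant near $0$. For $\gamma$ outside a discrete set, such an operator is Fredholm from $C^2_\gamma$ to $C^0_{\gamma-2}$, and its range is the annihilator of a finite-dimensional space of solutions of $\mathcal L\psi=0$ on $M^*$ [17, 18].

It suffices to show that $\psi$ is constant if it also annihilates the variations of $\Phi$ by all $\mathfrak n$-valued forms compactly supported in $B_\rho\setminus\{0\}$. That condition says that on this punctured ball
$$\dot\omega:=\operatorname{Ad}(u_*^{-1})d\psi=\mathsf c\,\dot\beta$$
for a $\mathfrak k$-valued form $\dot\beta$. The identity $d\dot\omega+[\omega_*\wedge\dot\omega]=0$ gives, in weights $2$, $3$ and $4$,
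$$d\dot\beta=0,\qquad[\alpha\wedge\dot\beta]=0,\qquad[\beta\wedge\dot\beta]=0 .$$
By Lemma 3.2, $\dot\beta=[P\alpha,n]$ and $[\alpha\wedge P\alpha]=0$, so $\dot\beta=0$. Thus $\psi$ is constant near $0$. Constants solve $\mathcal L\psi=0$, and the principal part of $\mathcal L$ is an invertible matrix times the Laplacian. By unique continuation $\psi$ is constant. ∎

Next we produce a supply of $1$-forms. Let $P,F$ be rational $m\times m$ matrices, with $P$ symmetric positive definite and $\operatorname{tr}PF=0$. Consider
$$\int_M|d\theta|^2+\langle P\zeta,\zeta\rangle,\qquad\zeta=dz+\theta\,dx,\tag{4-1}$$
where $\theta\colon M\to\mathbb R$, and $z\colon\mathbb R^m\to\mathbb R^m$ with $z-Fx$ periodic. The quadratic part is elliptic, and vanishes only when $\theta=0$ and $z$ is constant. So (4-1) has a unique critical point $(\theta,\zeta)$, depending smoothly on $g$.

**Lemma 4.3.** *Let finitely many smooth $1$-forms on $M$ and a tolerance be given. There are a symmetric trigonometric polynomial matrix $\Psi$, with $\operatorname{div}\Psi=0$ and $\Psi(0)=0$, and finitely many pairs $(P_l,F_l)$, with the $P_l$ as small as we wish, such that the following holds. For $\sigma=I+t\Psi$ and all small $t\neq0$, each given form is within the tolerance, in $C^2$, of a linear combination of components of $d\theta_l$, $\zeta_l$ and $dx$.*

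*Proof.* We may suppose that the forms are trigonometric polynomials. Let $\Xi$ contain one representative of each pair $\pm k$ of their non-zero frequencies. For $k\in\Xi$ choose independent traceless symmetric matrices $\Psi_k,\Psi_k'$ which kill $k$, and set
$$\Psi=\sum_{k\in\Xi}\big(\Psi_k(\cos k\cdot x-1)+\Psi_k'\sin k\cdot x\big).$$
Regarding $\zeta$ as a matrix, the Euler-Lagrange equations of (4-1) in flat coordinates are
$$\operatorname{div}(\zeta\sigma)=0,\qquad \operatorname{div}(\sigma\nabla\theta)=\operatorname{tr}(P\zeta\sigma).$$
At $t=0$ the solution is $\theta=0$, $\zeta=F\,dx$. Differentiating in $t$ shows that $\dot\zeta$ is the coclosed part of $\dot\theta\,dx$, and that
$$\dot\theta=\text{const}-\sum_{k\in\Xi}\frac{\operatorname{tr}(PF\Psi_k)\cos k\cdot x+\operatorname{tr}(PF\Psi_k')\sin k\cdot x}{|k|^2+\operatorname{tr}P-k^TPk/|k|^2}.$$
The denominators are pairwise non-proportional affine functions of $P$, so their reciprocals are linearly independent on every open set. Also $PF$ is an arbitrary rational traceless matrix. Hence finitely many $\dot\theta_l$, with $P_l$ small, span all the functions $\cos k\cdot x$ and $\sin k\cdot x$, $k\in\Xi$, modulo constants.

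The components of $d\dot\theta_l$, $\dot\zeta_l$ and $dx$ then span all $1$-forms with these frequencies. Finally, $d\theta_l/t\to d\dot\theta_l$ and $(\zeta_l-F_l\,dx)/t\to\dot\zeta_l$ smoothly. ∎

**The target.** Let $\mathfrak a$ be the space of vectors $z=((\theta_l,z_l)_l,w)$, with $\theta_l\in\mathbb R$ and $z_l,w\in\mathbb R^m$, and with squared norm $\sum(\theta_l^2+z_l^TP_lz_l)+|w|^2$. For $b\in\mathbb R^m$ put
$$z\cdot b=((0,\theta_lb)_l,0),\qquad \mathbf Fb=((0,F_lb)_l,b).$$
Let $H=\mathbb R^m\times\mathfrak a$, with product $(b,z)(b',z')=(b+b',z+z'-z\cdot b')$. This group is $2$-step nilpotent, with left-invariant forms
$$db,\qquad\eta=dz+z\cdot db.$$
If $k_0$ is a common denominator of the $F_l$, the conditions $b,w,k_0z_l\in2\pi\mathbb Z^m$ and $\theta_l\in\mathbb Z$ define a lattice. Let $N$ be the quotient of $G\times H$, on the left, by the product of this lattice with a lattice of $G$.

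Let $\mathcal H$ be the homotopy class of the map $M\to N$ induced by $x\mapsto(1,x,\mathbf Fx)$. Every map in $\mathcal H$ has a lift
$$U=(u,b,z),\qquad\text{with }u,\ b-x,\ z-\mathbf Fx\text{ periodic}.\tag{4-2}$$
Write $\Omega=(\omega,db,\eta)$. For $\varepsilon>0$ and a linear map $S\colon\mathfrak g\to\mathfrak a$, give $G\times H$ the left-invariant metric
$$|\Omega|^2=|\omega|^2+\varepsilon^{-2}|db|^2+\varepsilon^{-1}|\mu|^2,\qquad\mu=\eta+\varepsilon S\omega.\tag{4-3}$$
Then $U$ is harmonic if and only if $u$ is $A$-harmonic with $A=S^*\mu$, and
$$\int\langle\mu,d\psi+\psi\cdot db\rangle=0,\qquad\int\langle db,d\psi\rangle+\varepsilon\langle\mu,z\cdot d\psi\rangle=0\tag{4-4}$$
for all test functions $\psi$ with values in $\mathfrak a$ and $\mathbb R^m$ respectively.

**Proposition 4.4.** *Fix $\rho$. We can choose $H$, with the $P_l$ arbitrarily small, and an analytic metric $g$ arbitrarily close to the flat one, so that the following holds. For all small $\varepsilon>0$ there are $S$ and a harmonic map $\bar U$ on $M^*$ of the form (4-2), with $\bar u=\exp(\xi)u_0$, such that*
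$$\|\xi\|_{C^2_\gamma}+\|\bar A-A_0\|_{C^1_{\gamma-1}}+\|d\bar b-dx\|_{C^1_{\gamma-1}}$$
*is less than a prescribed positive number. As $\varepsilon\to0$, the map $S$ and the functions $\bar\theta_l$ remain bounded, and $\bar\mu$ remains bounded in $C^1_{\gamma-1}$.*

*Proof.* Apply Lemma 4.3 to the components of $A_0,\dots,A_d$. Since $\operatorname{div}\sigma=0$, the forms $dx^k$ are harmonic. So for $\varepsilon=0$ equations (4-4) are solved by $b=w=x$ and the critical points of (4-1). Call the resulting form $\eta_0$.

There are linear maps $S_0,\dots,S_d$, vanishing on $\mathsf c\,\mathfrak k$, with $S_k^*\eta_0$ as close to $A_k$ in $C^2$ as we wish. Put $S=S_0+\sum\lambda_kS_k$. By Lemma 4.2 and the implicit function theorem, for a small tolerance and then small $t$, the equation $\Phi(\xi,S^*\eta_0,\sigma)=0$ has a small solution $(\xi,\lambda)$. The differential in $(\xi,\lambda)$ is still surjective there. Fix $t$.

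To treat $\varepsilon\neq0$, write $SZ=S'Z^1+S''Z$, where $S'v=S(\mathsf sv)$. Then $S''$ kills $V$, so $S''\omega\in C^1_{\gamma-1}$. Also $\omega^1=dy$, where $y=(\log u)^1$. In terms of $\hat z=z+\varepsilon S'y$,
$$\mu=d\hat z+(\hat z-\varepsilon S'y)\cdot db+\varepsilon S''\omega .$$
Let the components of $b-x$ and $\hat z-\mathbf Fx$ range over $\mathbb R\oplus C^2_\gamma$. Then $\mu\in C^1_{\gamma-1}$. The expression $\Phi(\xi,S^*\mu,\sigma)$ and the strong forms of (4-4) define a smooth map into $C^0_{\gamma-2}$, also at $\varepsilon=0$. All its components, except those of the $\theta_l$-equations, are divergences with integral zero. We restrict the target space accordingly.

At $\varepsilon=0$ equations (4-4) do not involve $(\xi,\lambda)$. Their linearization is a compact perturbation of the Laplacian $\mathbb R\oplus C^2_\gamma\to C^0_{\gamma-2}$, so has index zero before the target is restricted. An element of the kernel has harmonic, hence constant, $b$-component. By uniqueness for (4-1), the kernel consists exactly of the constants in $b,z_l,w$. So the linearization maps onto the restricted space.

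The full differential is thus block triangular, Fredholm and surjective. The implicit function theorem gives solutions for small $\varepsilon$. They are smooth on $M^*$ by elliptic regularity. ∎

From now on, a prime on a quantity associated with a map $U$ denotes its difference from the same quantity for $\bar U$. Norms $\|\cdot\|$ are those of $L^2(M)$. Integration by parts across $0$ is justified, since $\bar\Omega=O(1/|x|)$ and $m\geq5$. The next estimate needs no bound on the energy.

**Lemma 4.5.** *For small $\varepsilon$, every smooth harmonic map $U$ of the form (4-2) satisfies*
$$\varepsilon^{-2}\|db'\|^2+\varepsilon^{-1}\|\mu'\|^2\le C\varepsilon\|\omega'\|^2,$$
*where $C$ is independent of $U$ and $\varepsilon$.*

*Proof.* We have $\eta'=dz'+z'\cdot d\bar b+z'\cdot db'+\bar z\cdot db'$. Put
$$I_1=\int\langle\mu',z'\cdot d\bar b\rangle,\quad I_2=\int\langle\mu',z'\cdot db'\rangle,\quad I_3=\int\langle\mu',\bar z\cdot db'\rangle,\quad I_4=\int\langle\bar\mu,z'\cdot db'\rangle .$$
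Testing (4-4) with $z'$ and $b'$, for both maps, gives
$$\int\langle\mu',\eta'\rangle=I_3-I_4,\qquad\varepsilon^{-1}\|db'\|^2=-I_2-I_3-I_4.\tag{4-5}$$
Let $\mu^\circ$ consist of the $z_l$-components of $\mu$. It is coclosed, so $\int\langle\mu'^\circ,\eta'\rangle=I_1+I_2+I_3$. This eliminates the cubic term $I_2$:
$$\varepsilon^{-1}\|db'\|^2=I_1-I_4-\int\langle\mu'^\circ,\eta'\rangle.\tag{4-6}$$

Adding a constant to $z'$ does not change $I_2$ or $I_4$, since $\mu^\circ$ and $\bar\mu^\circ$ are coclosed. It does not change $I_1+I_2+I_4$ either, by the first equation of (4-4) with $\psi$ constant. So in $I_1$ and $I_4$ we may subtract the mean of $\theta'$. The Hardy and Poincaré inequalities then give
$$|I_1|\le C\|\mu'\|\|\eta'\|,\qquad|I_4|\le C\|\eta'\|\|db'\|.$$
Also $|I_3|\le C\|\mu'\|\|db'\|$ and $\|\eta'-\mu'\|\le C\varepsilon\|\omega'\|$. Hence (4-5) and (4-6) give in turn
$$\|\mu'\|\le C(\|db'\|+\varepsilon\|\omega'\|),\qquad\varepsilon^{-1}\|db'\|^2\le C(\|db'\|+\varepsilon\|\omega'\|)^2 .$$
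For small $\varepsilon$ the result follows. ∎

**Proposition 4.6.** *There is a sequence of these constructions, indexed by $j\to\infty$, with the following properties. Norms and inner products on the Lie algebra of $G\times H$ are those of (4-3).*

(a) *The metrics $g$ converge smoothly to the flat metric, and the Lie brackets are uniformly bounded.*

(b) *$\bar\omega$ and $\bar A$ tend to zero in $L^2(M)$. They, $\operatorname{ad}\bar\Omega$ and $\langle\bar\Omega,[\cdot,\cdot]\rangle$ tend to zero in $C^1_{\rm loc}(M^*)$.*

(c) *On $B_2\setminus\{0\}$ we have $|\operatorname{ad}\bar\Omega(X_0)|+|x|\,|\langle\bar\Omega,[\cdot,\cdot]\rangle|\le C_0\sqrt m$.*

(d) *If $U$ is a smooth harmonic map in $\mathcal H$ and $\delta=\Omega-\bar\Omega$, then $|A'|\le o(1)|\delta|$ pointwise, and $\|\delta\|^2-\|\omega'\|^2\le o(1)\|\delta\|^2$.*

*Proof.* Take $\rho=1/j$ and $|P_l|\le1/j$, with the errors in Proposition 4.4 tending to zero, and choose $\varepsilon$ last. A unit vector $Z$ has $|Z_{\mathfrak g}|\le1$ and $|Z_b|\le\varepsilon$, and $|Z_{\mathfrak a}|\le2\sqrt\varepsilon$ for small $\varepsilon$. The $H$-part of $[Z,\tilde Z]$ is $\pm(Z_{\mathfrak a}\cdot\tilde Z_b-\tilde Z_{\mathfrak a}\cdot Z_b)$. This gives (a). It also gives, for a tangent vector $X$,
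$$|\operatorname{ad}\bar\Omega(X)|\le C_0\big(|\bar\omega X|+j^{-1/2}|d\bar b(X)|+\sqrt\varepsilon\,|\bar\eta X|\big),$$
$$|\langle\bar\Omega,[\cdot,\cdot]\rangle|\le C_0\big(|\bar\omega|+|\bar A|+\sqrt\varepsilon\,|\bar\mu|\big),$$
and likewise for derivatives. Now (b) and (c) follow from Lemma 4.1 and Proposition 4.4, after discarding finitely many $j$. Part (d) follows from $|\mu'|\le\sqrt\varepsilon\,|\delta|$ and Lemma 4.5. ∎

## 5. Main Theorem

The following result implies Theorem A.

**Theorem 5.1.** *If $m$ is sufficiently large, then for all large $j$ the class $\mathcal H$ contains no harmonic map.*

Suppose that for infinitely many $j$ it contains one, $U$. We suppress $j$ and pass to subsequences freely. Constants $c,C>0$ may depend on $m$, but not on $j$. Put
$$\delta=\Omega-\bar\Omega,\qquad e=|\delta|^2,\qquad E=\int_Me,\qquad K=M\setminus B_1,$$
and write $e(W)=\int_We$. Then $0<E<\infty$, since $\bar\Omega$ is square integrable and unbounded. We show that $E\le Ce(K)$, and then that $e(K)=o(E)$.

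**Lemma 5.2.** *If $m$ is sufficiently large, then $E\le Ce(K)$.*

*Proof.* Integrate Lemma 2.1, for $G\times H$, against $X=\chi(|x|)X_0$. The boundary term on $\partial B_s$ is $O(s^{m-2})$, and disappears as $s\to0$. On $B_1$ we have $\langle\mathcal T,\nabla X\rangle=(\frac{m-2}2+o(1))e$. By Proposition 4.6(c),
$$\big(\tfrac{m-2}2-o(1)\big)\,e(B_1)\le C_0\sqrt m\,e(B_1)+Ce(K).$$
For large $m$ the first term on the right is absorbed. ∎

This is the only place where $m$ must be large.

We record some local estimates. Away from $0$, (2-3), Lemma 2.1 and Proposition 4.6 give
$$|\operatorname{div}\mathcal T|\le Ce,\qquad|\nabla^*\nabla\delta|\le C(1+|\delta|)|\nabla\delta|+C|\delta|.\tag{5-1}$$
Let $B_s(x)$ be a geodesic ball, with $x\notin B_{1/4}$ and $s$ less than a fixed small radius. The first inequality gives the usual monotonicity formula:
$$\Theta(x,s)=\exp(Cs)\,s^{2-m}e(B_s(x))$$
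is non-decreasing in $s$. The second gives $\operatorname{div}\nabla e\ge-C(e^2+e)$. Schoen's small energy estimate [20, Theorem 2.2] is proved from these two facts alone. So if $\Theta(x,s)$ is below a fixed constant, then
$$s^2e\le C\Theta(x,s)\quad\text{on }B_{s/2}(x).\tag{5-2}$$

Fix a small dyadic side length $\ell_0$ for $M$. For $x\notin B_{1/2}$ define the *regularity scale*
$$r(x)=\max\{s\le\ell_0:|\delta|\le1/s\text{ on }B_s(x)\}.$$
It is positive and $1$-Lipschitz. Interior estimates for (5-1) give $|\nabla\delta|\le Cr^{-2}$. All these estimates hold for forms with values in a Hilbert space, so they do not depend on $\dim N$. By (5-2),
$$r(x)\le s<\ell_0\quad\Longrightarrow\quad\Theta(x,4s)\ge c.\tag{5-3}$$

**Lemma 5.3.** *If $E\to0$, then $e(K)=o(E)$.*

*Proof.* By (5-2) and interior estimates, $\omega'/\sqrt E$ converges uniformly on $K$, and weakly in $L^2(M)$. Subtract equations (2-1) and (2-2) for $\bar u$ from those for $u$, and use Proposition 4.6(b),(d). The limit is then closed and coclosed on $M^*$. Being in $L^2$, it is so on $M$, and it is therefore constant.

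Take a coordinate circle in $K$, and left-translate $u$ and $\bar u$ so that both equal $1$ at one of its points. On this circle $k=u\bar u^{-1}$ satisfies
$$k^{-1}dk=\operatorname{Ad}(\bar u)\omega',\qquad \bar u\to1,\qquad \log k=O(\sqrt E).$$
Since $\oint d\log k=0$, we get $\oint\omega'=o(\sqrt E)$. So the limit is zero, and Proposition 4.6(d) completes the proof. ∎

From now on suppose that $E$ tends to a limit in $(0,\infty]$. Constants may depend on a lower bound for $E$. Put
$$q=|\delta|^2-|\omega'|^2+\operatorname{dist}(\omega',V)^2,$$
and let $\mathcal G$ be the Green operator of the flat torus.

**Lemma 5.4.** (i) $\int_Mq=o(E)$.

(ii) *For every bounded $(\mathfrak p\oplus\mathfrak k)$-valued $1$-form $a$ of mean zero, with the flat pairing,*
$$\Big|\int\langle a,(\omega^1,\omega^2)\rangle\Big|\le CE\,\|\nabla\mathcal Ga\|_{\rm BMO}+o(\sqrt E)\,\|a\| .$$

*Proof.* By Proposition 4.6, $\|A\|=o(\sqrt E)$ and $\|\omega\|\le C\sqrt E$.

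(i) Vary $u\colon M\to G$ by the automorphisms $\exp(tD)$. This gives
$$\int h(\omega_i,D\omega_i)=-\int A_i(D\omega_i)=o(E).$$
The integrand on the left controls $\operatorname{dist}(\omega,V)^2$. Now use Proposition 4.6(b),(d).

(ii) Let $p^k=p(e_k\,\cdot)$. Equations (2-1) and (2-2) include
$$\omega^1=dy,\quad d\omega^2=-[dy\wedge dy],\quad\operatorname{div}p^4=0,\quad\operatorname{div}p^3(v)=-2p^4_i([(dy)_i,v]).$$
By (3-3) and (i), $\sigma p^3+2\omega^1$ and $\sigma p^4+\omega^2$ are $o(\sqrt E)$ in $L^2$.

Insert the flat Hodge decomposition $a=d(d^*\mathcal Ga)+d^*(d\mathcal Ga)$. In the exact part, replace $(\omega^1,\omega^2)$ by $(-\frac12\sigma p^3,-\sigma p^4)$, with error $o(\sqrt E)\|a\|$. After integration by parts each term has the form $\int f\,Y\cdot\nabla y^k$. Here $f$ is a component of $\nabla\mathcal Ga$, and $Y$ is divergence-free with $\|Y\|\le C\sqrt E$. The div-curl theorem [7] and Hardy-BMO duality bound such a term by $C\|f\|_{\rm BMO}\|Y\|\|\nabla y\|$. ∎

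Below, *cubes* are dyadic cubes $Q$ which meet $K$ and have side $\ell=\ell_Q\le\ell_0$.

**Definition.** A cube $Q$ is *$\Lambda$-thin* if
$$|\{x\in3Q:r(x)\le\lambda\ell\}|\le\Lambda\lambda^{3/2}\ell^m\qquad\text{for all }0<\lambda<1 .$$

**Lemma 5.5.** *There is $\Lambda_0$ such that, for $\Lambda\ge\Lambda_0$, the cubes which are not $\Lambda$-thin satisfy $\sum\ell_Q^{m-2}\le CE/\Lambda$.*

*Proof.* Let $\nu_x$ be the measure $-d_s(1+\Theta(x,s))^{-1/2}$. It is positive, with mass at most $1$. For a large fixed $C_1$ put
$$W_Q=\ell^{2-m}\int_{C_1Q}e(x)\int_0^{C_1\ell}(s/\ell)^{1/2}\,d\nu_x(s)\,dx .$$
Summing a geometric series gives $\sum W_Q\ell_Q^{m-2}\le CE$. It therefore suffices to show that $Q$ is $C(1+W_Q)$-thin.

Let $t=4\lambda\ell$, and take a maximal $10t$-separated set $\{x_k\}$ in $3Q\cap\{r\le\lambda\ell\}$. We must bound its cardinality by $C(1+W_Q)\lambda^{3/2-m}$. Put $\Theta_0=\ell^{2-m}\sum e(B_{5t}(x_k))$. Call $x_k$ *light* if $e(B_{5t}(x_k))\le c_1\Theta_0t^{m-2}$, for a small constant $c_1$. At most $C\lambda^{2-m}$ points are not light.

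Let $x_k$ be light. On $B_{4t}(x_k)$ put $s(x)=t-\frac14\operatorname{dist}(x,x_k)$, and maximize $s(x)^{m-1}e(B_{s(x)}(x))$. Let $x^*$ be a maximum point, $s=s(x^*)$ and $\Theta_1=s^{2-m}e(B_s(x^*))$. Compare $x^*$ with $x_k$, using (5-3), and with the points of $B_{2s}(x^*)$, where $s(\cdot)\ge s/2$. This gives
$$\Theta_1\ge c\,(t/s)^{2m-3},\qquad e(B_{2s}(x^*))\le Ce(B_s(x^*)).$$
Monotonicity gives $\Theta_1\le Cc_1\Theta_0$. So if $c_1$ is small, every $x\in B_s(x^*)$ has
$$\Theta(x,s)\le C_2\Theta_1,\qquad\Theta(x,C_1\ell)\ge c\,\Theta_0\ge2C_2\Theta_1 .$$
Thus $\nu_x([s,C_1\ell])\ge c\,\Theta_1^{-1/2}$. The ball $B_s(x^*)$ therefore contributes to $W_Q$ at least
$$c\,\ell^{2-m}(s/\ell)^{1/2}\,\Theta_1^{1/2}s^{m-2}\ge c\,\lambda^{m-3/2}.$$
These balls are disjoint, so there are at most $CW_Q\lambda^{3/2-m}$ light points. ∎

For $0<\kappa<1$ divide $K$ into
$$K_+=K\cap\{r|\delta|>\kappa\},\qquad K_-=K\cap\{r|\delta|\le\kappa\}.$$

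**Lemma 5.6.** *For fixed $\kappa$, $e(K_+)=o(E)$.*

*Proof.* We use the following observation, both before and after rescaling. Suppose that $r$ is bounded below on an open set, and that $\int q\to0$ there. Then $q\to0$ locally uniformly. By Proposition 4.6(b),(d), a subsequence of the $\omega'$ converges locally uniformly to a solution of the kind in Proposition 3.3.

*Step 1: $e(K\cap\{r\ge r_0\})=o(E)$ for each fixed $r_0>0$.* This is clear if $E\to\infty$. Otherwise $r$ converges uniformly, and by (5-3) the zero set of its limit has finite $(m-2)$-dimensional measure. The complement of this set in $M\setminus\overline{B_{1/2}}$ has connected preimage in $\mathbb R^m$. There $\omega'$ converges to a periodic solution, which is zero by Proposition 3.3.

*Step 2: small scales.* Fix a large power of two $R\ge1/\kappa$. Let $\mathcal W$ be the set of cubes $Q$ with $\ell\le\ell_0/R$ which contain a point $x_Q\in K_+$ with $\ell\le r(x_Q)<2\ell$. By Step 1,
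$$e(K_+)\le o(E)+C\sum_{\mathcal W}\ell_Q^{m-2}.\tag{5-4}$$
Let $\hat Q\supset Q$ be the cube of side $R\ell$. We discard two families from $\mathcal W$.

First discard $Q$ if $\hat Q$ is not $R^m$-thin. By Lemma 5.5, these cubes contribute at most $CR^{2-m}E$ to the sum.

Next discard $Q$ if the integral of $q$ over $3\hat Q\cap\{r\ge\lambda\ell\}$ exceeds $\lambda\ell^{m-2}$, where $\lambda$ is small. Since $r\le CR\ell$ on $3\hat Q$, these sets overlap at most $C(R)|\log\lambda|$ times. By Lemma 5.4(i) we can let $\lambda\to0$ so slowly with $j$ that these cubes contribute $o(E)$.

Take any sequence of remaining cubes, with $j\to\infty$, and rescale $\hat Q$ to unit size. The rescaled functions $r$ subconverge uniformly. By thinness, the zero set of the limit has dimension at most $m-\frac32$, so it does not disconnect the interior of $3\hat Q$. On the complement the observation applies, and the limit is non-zero because $x_Q\in K_+$.

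Fix $\lambda_1\le1/R$ with $R^m\lambda_1^{3/2}\le\frac12$. It follows from Proposition 3.3 that, for large $j$, every remaining $\hat Q$ has an associated point $x_0$ such that
$$c\le|x-x_0|\,|\delta(x)|\le C\qquad\text{on }\hat Q\cap\{r\ge\lambda_1R\ell\}.\tag{5-5}$$
Here $c$ and $C$ are independent of $R$ and $\kappa$.

By (5-5), $|x_Q-x_0|\le C\ell/\kappa$. So $\hat Q$ arises from at most $C\kappa^{-m}$ cubes $Q$, and $|x-x_0|\le CR\ell$ on $\hat Q$. The set in (5-5) fills at least half of $\hat Q$. Hence $|\delta|$ is comparable to $1/(R\ell)$ on a subset filling at least a quarter of $\hat Q$. On such a subset $|\delta|$ determines the size of $\hat Q$ up to a bounded factor, so these subsets have bounded overlap. Therefore $\sum_{\hat Q}(R\ell)^{m-2}\le CE$.

Now (5-4) gives $e(K_+)\le o(E)+C\kappa^{-m}R^{2-m}E$, and $R$ is arbitrarily large. ∎

**Lemma 5.7.** *$e(K_-)\le C\kappa E+o(E)$, with $C$ independent of $\kappa$.*

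*Proof.* Let $\phi$ equal $(\omega'^1,\omega'^2)$ on $K_-$, and zero elsewhere. On $K_-$ we have $e\le C(q+|\phi|^2)$. By Lemma 5.4(i) and Proposition 4.6(b), it suffices to bound $\int\langle\phi,(\omega^1,\omega^2)\rangle$ by $C\kappa E+o(E)$.

*Step 1: decomposition.* For $x\in K_-$, let $Q(x)$ be the smallest cube containing $x$ which either is not $\Lambda_0$-thin or has side $\ell_0$. It exists because $r$ has a positive minimum. Call these finitely many cubes *tops*. Write $\phi=\sum\phi_Q$, where $\phi_Q$ is the restriction of $\phi$ to $\{x:Q(x)=Q\}$.

Any cube $I\subsetneq Q$ meeting this last set is $\Lambda_0$-thin. Integrating the thinness inequality gives
$$\int_I|\phi|\le C\kappa\int_Ir^{-1}\le C\kappa\,\ell_I^{m-1}.\tag{5-6}$$
In particular $\int|\phi_Q|\le C\kappa\ell_Q^{m-1}$.

Let $\pi_Q$ be the $L^2(Q)$-projection of $\phi_Q$ onto forms with affine coefficients, extended by zero. Put $a_Q=\phi_Q-\pi_Q$ and $a=\sum a_Q$. Then $|\pi_Q|\le C\kappa/\ell_Q$. At each point the sum of these bounds is dominated by that of the smallest top containing it. So by Lemma 5.5,
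$$\|\phi-a\|^2\le C\kappa^2\sum_{\rm tops}\ell_Q^{m-2}\le C\kappa^2E.\tag{5-7}$$

*Step 2: for every ball $B$ of radius $s$,*
$$\sum_Q\min(\ell_Q,s)\int_B|a_Q|\le C\kappa s^m.\tag{5-8}$$
On a top $Q$ we have $r\le C\ell_Q$, because either $\ell_Q=\ell_0$ or $3Q$ meets $\{r\le\ell_Q\}$. Also $Q$ has a thin child, on half of which $r\ge c\,\ell_Q$. So $r$ is comparable to $\ell_Q$ on a fixed proportion of $Q$, and these subsets have bounded overlap. The tops meeting $B$ with $\ell_Q\le s$ thus have total volume at most $Cs^m$. Each contributes at most $C\kappa|Q|$ to (5-8).

For the tops with $\ell_Q>s$, the terms $\pi_Q$ contribute a geometric series with sum at most $C\kappa s^m$. For the terms $\phi_Q$, cover $B\cap K$ by boundedly many cubes with side in $(s/2,s]$. Each of these on which some such $\phi_Q$ is non-zero satisfies (5-6). This proves (5-8).

*Step 3: $\|\nabla\mathcal Ga\|_{\rm BMO}\le C\kappa$.* Write the kernel of $\nabla\mathcal G$ as $\sum k_s$, over dyadic $s\le C$. Here $k_s$ is supported within distance $s$ of $0$, and $|\nabla^lk_s|\le Cs^{1-m-l}$ for $l\le3$. Put $f_s=k_s*a$. Since $a_Q$ is orthogonal to affine functions,
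$$|f_s(x)|+s|\nabla f_s(x)|\le Cs^{1-m}\sum_Q\min(1,\ell_Q^2/s^2)\int_{B_{Cs}(x)}|a_Q|.\tag{5-9}$$
By (5-8) this is at most $C\kappa$. So on a ball $B$ of radius $t$, the oscillation of $\sum_{s>t}f_s$ is at most $C\kappa$. Integrating (5-9), and using (5-8) again, gives
$$\sum_{s\le t}\int_B|f_s|\le C\sum_Q\min(\ell_Q,t)\int_{CB}|a_Q|\le C\kappa t^m .$$
This proves the BMO bound. The lemma now follows from Lemma 5.4(ii) and (5-7). ∎

*Proof of Theorem 5.1.* Along a subsequence, $E$ has a limit in $[0,\infty]$. If the limit is zero, then $e(K)=o(E)$ by Lemma 5.3. Otherwise Lemmas 5.6 and 5.7 give $\limsup e(K)/E\le C\kappa$ for every $\kappa\in(0,1)$. In both cases this contradicts Lemma 5.2. ∎

**Remark.** The harmonic map heat flow starting from any map in $\mathcal H$ has unbounded gradient, in finite or infinite time. Otherwise it would subconverge to a harmonic map in $\mathcal H$, as in [9].
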